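\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cn}{\mathbb{C}^n}
\newcommand{\hn}{\mathbb{H}^n}
\newcommand{\Leb}{\mathcal{L}^n}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\G}{\Gamma}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Monge's transport problem in Carnot-Carath\'eodory spaces]{Monge's transport problem in Carnot-Carath\'eodory spaces and in branching spaces}
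\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Monge transport problem, Optimal transport map, Sub-Riemannian distance, Abnormal curve, Measure Contraction Property}
\subjclass[2020]{49Q22 (53C17)}

\begin{abstract}
We solve Monge's transport problem with distance cost and absolutely continuous initial measure on complete sub-Riemannian manifolds of step two, of dimension at most four, or with a generic distribution of any rank. We also solve it in every space with the Measure Contraction Property, branching or not. In all these cases optimal maps are dense among optimal plans. The result does not extend to all Carnot-Carath\'eodory distances: it fails in the Heisenberg group $\hn$, $n\ge2$, for some smooth and strictly convex horizontal norm.
\end{abstract}

\maketitle

\section{Introduction}

Given two Borel probability measures $\mu$ and $\nu$ on a metric space $(X,d)$, Monge's transport problem asks for a minimizer of
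\[
T\mapsto\int_X d(x,T(x))\,d\mu(x)
\]
among the measurable maps such that $T_\sharp\mu=\nu$. Its relaxation by Kantorovich minimizes $\int d\,d\g$ among transport plans, i.e., measures $\g$ on $X\times X$ with marginals $\mu$ and $\nu$. We denote the relaxed minimum by $W_1(\mu,\nu)$ and the set of optimal plans by $\Pi_1(\mu,\nu)$.

De Pascale and Rigot \cite{dpr} solved Monge's problem in the sub-Riemannian Heisenberg group $\hn$, for compactly supported measures with $\mu$ absolutely continuous. Their proof uses that $\hn$ is non-branching and has the Measure Contraction Property (MCP). Our main result uses neither, and it allows abnormal minimizers. It only excludes the \emph{degenerate} ones, which satisfy the Goh condition and for which the generalized Legendre form vanishes identically (Definition~\ref{degenerate}). We call a norm \emph{elliptic} if, away from the origin, its square is $C^2$ with positive definite Hessian.

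\begin{thm}\label{mainthm}
Let $(M,d)$ be a complete sub-Riemannian manifold or, more generally, a complete Carnot-Carath\'eodory space defined by an elliptic norm. Let $\m$ be a smooth positive measure and let $\mu,\nu$ be Borel probability measures with $\mu\ll\m$ and $W_1(\mu,\nu)<+\infty$. Assume that, for $\mu$-a.e. $x$, no minimal curve starting at $x$ is degenerate. Then Monge's transport problem has a solution. Moreover the optimal plans induced by maps form a dense $G_\delta$ subset of $\Pi_1(\mu,\nu)$.
\end{thm}

\begin{cor}\label{classes}
The assumption on minimal curves in Theorem~\ref{mainthm} is satisfied for every $\mu\ll\m$ in each of the following cases:
\begin{enumerate}
\item the step is at most two;
\item the distribution has rank two and step at most three, as in the Engel and Cartan groups;
\item the distribution has constant rank and $\dim M\le4$;
\item the distribution belongs to a suitable open dense set, for the Whitney topology, of distributions of any given rank $\ge2$ on $M$.
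\end{enumerate}
\end{cor}

When MCP is available, the same method needs no other geometric assumption.

\begin{thm}\label{mcpthm}
Let $(X,d,\m)$ be a complete separable length space, with $\m$ positive and finite on balls, which satisfies $\mathrm{MCP}(K,N)$ in the sense of \cite{ohta} for some $K\in\R$ and $N\in(1,+\infty)$. Then the conclusions of Theorem~\ref{mainthm} hold whenever $\mu\ll\m$ and $W_1(\mu,\nu)<+\infty$.
\end{thm}

In $\R^n$ Monge's problem is solvable for every norm \cite{cdp}. One could therefore hope that it is solvable for every Carnot-Carath\'eodory distance. This is false already in the Heisenberg group, and ellipticity in Theorem~\ref{mainthm} cannot be weakened to smoothness and strict convexity.

\begin{thm}\label{counter}
Let $n\ge2$. There is a strictly convex norm on the horizontal layer of $\hn$, of class $C^\infty$ away from the origin, and there are probability measures $\mu,\nu$ with smooth compactly supported densities, such that Monge's transport problem for the associated left invariant Carnot-Carath\'eodory distance has no solution.
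\end{thm}

We do not settle the case of an arbitrary \emph{sub-Riemannian} manifold, see Section~\ref{extensions}.

For the history of the problem in normed spaces we refer to \cite{ap,akp,cdp}, and for Riemannian and Finsler manifolds to \cite{fm,bb}. Bianchini and Cavalletti \cite{bc} solved it in non-branching MCP spaces, and this was extended to essentially non-branching spaces, see \cite{cav14,cav17}. Particular branching distances are treated in \cite{cav12,kob}. Combined with the measure contraction estimates of \cite{br}, these results cover for instance step two Carnot groups and compact real-analytic structures of step two. However MCP fails in the Engel group \cite{borza} and on some smooth compact manifolds of step two \cite{rz}, and sub-Riemannian geodesics can branch \cite{mr,rst}. The squared distance, which leads to a different problem, is studied in \cite{al,fr,bad}.

Our strategy has two independent parts. The first is a density bound: a positive part of any optimal plan can be moved a short way along transport rays with bounded compression. On manifolds we deduce from the second order conditions of Agrachev and Sarychev \cite{as} that the potential is, up to a linear function, monotone along an open cone. Related uses of the Goh condition appear in \cite{al,rif}. We then prove a version of the Monge-Mather shortening lemma (see \cite[Chapter~8]{villani}) for anisotropic boxes adapted to each ray. In MCP spaces we discretize the target, as in \cite{dpr,ch,cm}, and recover the prescribed marginal by a minimax argument. The second part shows that the density bound alone produces maps. That evolved sets should keep positive measure is a central idea of \cite{cdp,dpr,bc}, and secondary variational problems go back to \cite{ap,akp}. Here we use one secondary problem for each Borel set of targets and combine them by Baire's theorem. No decomposition into rays is needed, and this is why branching is harmless.

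Sections~\ref{opttrans} and~\ref{prelim} contain preliminaries and the proof of Corollary~\ref{classes}. In Section~\ref{rays} we study nondegenerate transport rays. The density bounds are proved in Section~\ref{density}, and Theorems~\ref{mainthm} and~\ref{mcpthm} in Section~\ref{conclusion}. Section~\ref{example} is devoted to Theorem~\ref{counter}, and Section~\ref{extensions} to the remaining cases.

\section{Preliminaries on optimal transportation}\label{opttrans}

Let $(X,d)$ be a proper metric space and let $\m$ be a Borel measure which is finite on bounded sets. We denote by $\pi_i$ the projections of a product onto its factors.

\subsection{Kantorovich potentials}
The set $\Pi(\mu,\nu)$ of transport plans is compact and metrizable for the weak topology. If $f,g$ are bounded Borel functions, then
\begin{equation}\label{e:cont}
\g\mapsto\int f(x)g(y)\,d\g(x,y)\quad\text{is continuous on }\Pi(\mu,\nu),
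\end{equation}
as one sees by approximating $f$ in $L^1(\mu)$ and $g$ in $L^1(\nu)$ by continuous functions with the same bounds. For $u$ in the set $\Lip_1(d)$ of $1$-Lipschitz functions we put
\[
\G_u:=\{(x,y);\ u(x)-u(y)=d(x,y)\}.
\]
This is a closed and transitive relation. If $(x,y)\in\G_u$ and $d(x,z)+d(z,y)=d(x,y)$, then $(x,z)$ and $(z,y)$ belong to $\G_u$.

\begin{thm}\label{duality}
If $W_1(\mu,\nu)<+\infty$, there is $u\in\Lip_1(d)$ such that $\Pi_1(\mu,\nu)$ is the nonempty compact set of plans concentrated on $\G_u$.
\end{thm}

Indeed some optimal plan is concentrated on some $\G_u$ by \cite[Theorem~5.10]{villani}. If $u_j$ is the truncation of $u$ at levels $\pm j$, then $\int(u_j(x)-u_j(y))\,d\g$ does not depend on $\g\in\Pi(\mu,\nu)$. The statement follows by monotone and dominated convergence.

\subsection{Bounded compression}
The following property links the two parts of the proof.

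\begin{defi}\label{bc}
A probability measure $\mu\ll\m$ has \emph{bounded compression} if the following holds. Let $u\in\Lip_1(d)$ and let $\g\neq0$ be a measure concentrated on $\G_u\cap\{x\ne y\}$ with $(\pi_1)_\sharp\g\le\mu$. Then there are a nonzero measure $\g'\le\g$ and a constant $C$ such that, for arbitrarily small $t>0$, one can find a measure $\omega$ on $X^3$ with
\begin{enumerate}
\item $(\pi_1)_\sharp\omega=(\pi_1)_\sharp\g'$ and $(\pi_3)_\sharp\omega=(\pi_2)_\sharp\g'$;
\item $(x,z)\in\G_u$, $(z,y)\in\G_u$ and $0<d(x,z)\le t$ for $\omega$-a.e. $(x,z,y)$;
\item $(\pi_2)_\sharp\omega\le C\m$.
\end{enumerate}
\end{defi}

\section{Preliminaries on Carnot-Carath\'eodory spaces}\label{prelim}

We refer to \cite{abb,asach} for the standard facts recalled here. Until Section~\ref{example}, $n$ is the dimension of the manifold. Euclidean norms and $L^2$-norms are both denoted by $|\cdot|$.

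\subsection{Carnot-Carath\'eodory distance}
Let $X_1,\dots,X_k$ be smooth bracket generating vector fields on a connected manifold $M$, and let $\|\cdot\|$ be a norm on $\R^k$. We set $X_v:=\sum_iv_iX_i$ for $v\in\R^k$. A curve $\s$ is horizontal with control $w\in L^2([0,T],\R^k)$ if $\dot\s=X_w(\s)$ a.e. The distance $d(x,y)$ is the infimum of $\int\|w\|$ over the horizontal curves from $x$ to $y$. Every sub-Riemannian distance arises in this way from a Euclidean norm. We assume $d$ complete. Then $(M,d)$ is proper, and any two distinct points $x,y$ are joined by a \emph{minimal curve}, by which we mean a horizontal curve defined on $[0,d(x,y)]$ with $\|w\|=1$ a.e.

We set $L:=\frac12\|\cdot\|^2$ and $J(w):=\int_0^TL(w)$. If the norm is elliptic, there are $c,C>0$ such that for all $v,v'\in\R^k$,
\begin{equation}\label{e:elliptic}
|\nabla L(v)-\nabla L(v')|\le C|v-v'|,\qquad
\langle\nabla L(v)-\nabla L(v'),v-v'\rangle\ge c|v-v'|^2 .
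\end{equation}
In particular $J$ has the Lipschitz gradient $\nabla J(w)=\nabla L\circ w$ on $L^2$.

\subsection{Degenerate curves}
A \emph{lift} of a horizontal curve is a covector $\lambda(s)\in T^*_{\s(s)}M$ transported by the flow of its control. In coordinates, $\dot\lambda=-\lambda\,DX_w(\s)$.

\begin{defi}\label{degenerate}
A horizontal curve $\s$ with control $w$ is \emph{degenerate} if it has a nonzero lift such that, for a.e. $s$ and all $i,j$, the covector $\lambda(s)$ annihilates the values at $\s(s)$ of
\[
X_i,\qquad [X_i,X_j],\qquad [[X_{w(s)},X_i],X_j].
\]
\end{defi}

The first condition says that $\lambda$ is an abnormal lift and the second is the Goh condition. For distributions of constant rank the notion does not depend on the generating vector fields.

\begin{proof}[Proof of Corollary~\ref{classes}]
Let $\mathcal D^j_x$ be the span at $x$ of the brackets of length at most $j$. Consider a degenerate minimal curve starting at $x$, with lift $\lambda$. By continuity $\lambda(0)$ annihilates $\mathcal D^2_x$. So the step at $x$ is at least three, which proves (i). If the rank is two, then $\dot\s(s)\neq0$ implies that the vectors in Definition~\ref{degenerate} span $\mathcal D^3_{\s(s)}$. Hence $\lambda(s)$ annihilates $\mathcal D^3_{\s(s)}$ for all $s$, and the step at $x$ is at least four. This proves (ii).

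For (iii) it now suffices to show that, for a.e. $x$, $\dim\mathcal D^j_x$ increases strictly with $j$ until it reaches $n$. Otherwise there are $j$, brackets $Z_1,\dots,Z_r$ of length at most $j$ with $r<n$, and a set $S$ of positive measure on which they form a basis of $\mathcal D^{j+1}$. Near a density point $x$ of $S$, each bracket of length at most $j+1$ is a smooth combination of the $Z_l$ plus a field that vanishes on $S$, hence is flat at $x$. By induction every bracket is such a combination plus a field flat at $x$. This contradicts the bracket generating condition.

For (iv) we use the theorem of Chitour, Jean and Tr\'elat \cite{cjt}: for an open dense set of distributions of a given rank $\ge2$, every nontrivial abnormal curve has corank one and minimal order. Corank one means that its abnormal lift is unique up to a factor. Minimal order implies that, for a.e. $s$, this lift does not annihilate $\mathcal D^2$ if the rank is at least three, and does not annihilate $\mathcal D^3$ if the rank is two. So no minimal curve is degenerate.
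\end{proof}

\subsection{The initial point map}
Fix $T\in(0,1]$ and a chart, identified with an open subset of $\R^n$. Given $q\in\R^n$ and $w\in L^2([0,T],\R^k)$, let $\s$ be the curve with control $w$ such that $\s(T)=q$, and set
\[
E(q,w):=\s(0)=:x.
\]
The map $E$ is smooth on the open set of pairs whose curve stays in the chart, and $E(q,\cdot)$ is weakly sequentially continuous on small closed balls.

Let $P_s$ be the differential at $x$ of the flow of $w$ from time $0$ to time $s$, and let $Y_s^v$ be the pull-back of $X_v$ by this flow. Then $\partial_sY^v_s$ is the pull-back of $[X_{w(s)},X_v]$, and the lifts of $\s$ are the covectors $\xi P_s^{-1}$. One has $D_wE=-B$, where
\[
Bv:=\int_0^TP_s^{-1}X_{v(s)}(\s(s))\,ds.
\]
Thus $\xi B=0$ exactly when $\xi P_s^{-1}$ is an abnormal lift. If $\xi B=0$ and $Bv=0$, then (see \cite[Chapter~20]{asach}, with time reversed)
\begin{equation}\label{e:hessian}
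\xi\,D^2_wE(v,v)=Q_\xi(v):=\iint_{0<r<s<T}\xi\,[Y_s^{v(s)},Y_r^{v(r)}](x)\,dr\,ds .
\end{equation}

The proof of the next lemma contains the classical Goh and generalized Legendre conditions \cite{as}. We derive them because our controls are merely bounded.

\begin{lem}\label{pointed}
Assume that $w$ is bounded and that $\s$ is not degenerate. Then there is a unit vector $e\in\R^n$ such that $\xi e<0$ for every $\xi\ne0$ for which $\xi B=0$ and $Q_\xi$ has finite positive index.
\end{lem}

\begin{proof}
Take such a $\xi$ and set $\lambda(s):=\xi P_s^{-1}$. For $s_0\in[0,T)$ and $a,b\in\R^k$, let
\[
\Omega(a,b):=\lambda(s_0)[X_a,X_b],\qquad G(a,b):=\lambda(s_0)[[X_{w(s_0)},X_a],X_b].
\]
For $\phi\in C_c^\infty((0,1),\R^k)$ set $v_\e(s):=\phi'((s-s_0)/\e)$. Then $\e^{-2}Q_\xi(v_\e)\to\int\Omega(\phi',\phi)$. If $\Omega\ne0$, this limit form takes a positive value, and rescaled copies of $\phi$ with disjoint supports show that it has infinite positive index. The same would then hold for $Q_\xi$. Hence $\Omega=0$ for every $s_0$.

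Let now $s_0$ be a Lebesgue point of $w$. Differentiating the identity $\Omega=0$ and using the Jacobi identity, we see that $G$ is symmetric. For $s_0<r<s<s_0+\e$ we have, uniformly,
\[
\xi[Y^a_s,Y^a_r](x)=\xi[Y^a_s-Y^a_r,Y^a_r](x)=(s-r)\,G(a,a)+o(\e).
\]
Taking $\phi=\psi a$ with $\psi$ scalar, we get $\e^{-3}Q_\xi(v_\e)\to-G(a,a)\int\psi^2$. Finiteness of the index forces $G(a,a)\ge0$.

The conditions $\xi B=0$, $\Omega=0$ for all $s_0$, and $G\ge0$ at all Lebesgue points define a closed convex cone of covectors. If it contains both $\xi$ and $-\xi$, then $G=0$, so $\xi=0$ since $\s$ is not degenerate. Finally, for a closed convex cone containing no line there is a vector $e$ on which all its nonzero elements are negative.
\end{proof}

\section{Properties of nondegenerate transport rays}\label{rays}

In this section and in Subsection~\ref{densitycc}, $M$ and $\mu$ are as in Theorem~\ref{mainthm}, and $u$ and $\g$ are as in Definition~\ref{bc}. We are free to replace $\g$ by a smaller nonzero measure. So we may assume that there are $T\in(0,1]$ and a chart such that, for $\g$-a.e. $(x,y)$, one has $d(x,y)\ge T$ and the closed $d$-ball of center $x$ and radius $T$ lies in the chart. Since $\|v\|\le\frac12+L(v)$, we have
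\begin{equation}\label{e:calib}
u(E(q,w))\le u(q)+\tfrac T2+J(w).
\end{equation}

A \emph{ray} is a pair $a=(q_a,w_a)$ such that $\|w_a\|=1$ a.e. and equality holds in \eqref{e:calib}. We write $\s_a$, $x_a=\s_a(0)$, $P^a_s$ and $B_a$ for the associated objects. Select in a $\g$-measurable way a minimal curve from $x$ to $y$. Its restriction to $[0,T]$ defines a ray $a(x,y)$. Let $\hat\g$ be the image of $\g$ in $\R^n\times L^2$ under this map. It is concentrated on nondegenerate rays, and its image under $a\mapsto x_a$ is absolutely continuous. We fix a nondegenerate ray $(q_0,w_0)$ in the support of $\hat\g$, and the vector $e$ given for it by Lemma~\ref{pointed}.

We first show that the initial point can be moved at linear cost within an open cone.

\begin{lem}\label{cone}
There are $r\in(0,\frac12]$ and $\delta,C>0$ with the following property. Let $\K$ be the open convex cone generated by the Euclidean ball $B(e,r)$. If $|q-q_0|+|w-w_0|\le\delta$, $h\in\K$ and $|h|\le\delta$, then
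\[
u(E(q,w)+h)\le u(q)+\tfrac T2+J(w)+C|h|.
\]
\end{lem}

\begin{proof}
We claim that there are $r$ and $C_1>0$ such that, whenever $|q-q_0|\le r$, $|w-w_0|\le r$ and a covector $p$ satisfies at $(q,w)$
\begin{equation}\label{e:multiplier}
|p\,D_wE|\le1,\qquad p\,D_w^2E(v,v)\le2|v|^2\quad\text{for all }v\in\ker D_wE,
\end{equation}
one has $ph\le C_1|h|$ for all $h\in\K$. If not, there are $(q_j,w_j)\to(q_0,w_0)$, $e_j\to e$ and covectors $p_j$ satisfying \eqref{e:multiplier} at $(q_j,w_j)$ with $p_je_j\to+\infty$. A limit point $\xi$ of $p_j/|p_j|$ satisfies $\xi e\ge0$, and $\xi B=0$ at $(q_0,w_0)$. A subspace of dimension $n+1$ meets each $\ker D_wE(q_j,w_j)$ nontrivially, so $\xi D^2_wE(q_0,w_0)$ is not positive definite on it. Since $\ker B$ has finite codimension, \eqref{e:hessian} shows that $Q_\xi$ has finite positive index. This contradicts Lemma~\ref{pointed} and proves the claim.

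Let $(q,w)$ and $h$ be as in the statement and set $\bar w:=w-\nabla J(w)/(2\Lambda)$. By \eqref{e:elliptic} we can fix $\Lambda$, independently of $w$, so large that $|\bar w-w|\le r/4$ and
\begin{equation}\label{e:major}
J(w')-J(w)\le\Lambda\big(|w'-\bar w|^2-|w-\bar w|^2\big)\quad\text{for all }w'.
\end{equation}
By weak compactness, for each $j\ge1$ the function
\[
(w',\theta)\mapsto|w'-\bar w|^2+j\,|E(q,w')-E(q,w)-\theta h|^2-2C_1|h|\,\theta
\]
has a minimum point $(w_j,\theta_j)$ on $\{|w'-w_0|\le r\}\times[0,1]$. Set $z_j:=E(q,w_j)-E(q,w)-\theta_jh$. Comparison with $(w,0)$ gives
\begin{equation}\label{e:compare}
|w_j-\bar w|^2+j|z_j|^2\le|w-\bar w|^2+2C_1|h|.
\end{equation}
If $\delta$ is small, it follows that $|w_j-\bar w|\le r/3$ and $|w_j-w_0|<r$. The first and second order conditions in $w'$ then show that $p:=-2j\langle z_j,\cdot\rangle$ satisfies \eqref{e:multiplier} at $(q,w_j)$. The derivative in $\theta$ at the minimum point is $ph-2C_1|h|<0$, hence $\theta_j=1$. By \eqref{e:major} and \eqref{e:compare}, $J(w_j)\le J(w)+2\Lambda C_1|h|$ and $E(q,w_j)\to E(q,w)+h$. We conclude by applying \eqref{e:calib} to $(q,w_j)$ and letting $j\to\infty$.
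\end{proof}

The next proposition replaces semiconcavity, which can fail in the presence of abnormal curves.

\begin{prop}\label{goodrays}
There are a compact set $\A$ of rays with $\hat\g(\A)>0$, a constant $C$ and covectors $p_a$, $a\in\A$, such that $|p_a|\le C$, $\nabla J(w_a)=p_aB_a$ and, for all $a,b\in\A$,
\begin{equation}\label{e:semiconcave}
u(x_a)-u(x_b)+p_b(x_a-x_b)\le C\big(|x_a-x_b|^2+\dist(x_a-x_b,\im B_b)\big).
\end{equation}
Here $\dist$ is the Euclidean distance. The set $\A$ can be taken inside any given neighborhood of $(q_0,w_0)$.
\end{prop}

\begin{proof}
Choose a compact set $\A_0$ of rays in the given neighborhood and within $\delta/2$ of $(q_0,w_0)$, with $\hat\g(\A_0)>0$, such that $A:=\{x_a;\ a\in\A_0\}$ has Euclidean diameter at most $\delta$. By Lemma~\ref{cone}, $u(x')\le u(x)+C|x'-x|$ whenever $x,x'\in A$ and $x'-x\in\K$. So for $C'$ large the function $f:=u-C'\langle e,\cdot\rangle$ is nonincreasing on $A$ in the directions of $\K$. The formula
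\[
x\mapsto\inf\big(\{f(x');\ x'\in A,\ x-x'\in\K\cup\{0\}\}\cup\{\max\nolimits_Af\}\big)
\]
extends $f|_A$ to a bounded function on $\R^n$ with the same property. In a basis contained in $\K$ this extension is nonincreasing in each variable, and such functions are differentiable a.e. \cite{cc}. Hence a.e. $x\in A$ is a density point of $A$ at which $|u(x')-u(x)|\le C_x|x'-x|$ for all $x'\in A$.

Let $x_a$ be such a point. We claim that for some $C_a$, all $b\in\A_0$ and all $|v|\le\delta/2$,
\begin{equation}\label{e:calm}
u(x_a)\le u(x_b)+J(w_b+v)-J(w_b)+C_a\,|E(q_b,w_b+v)-x_a|.
\end{equation}
Set $z:=E(q_b,w_b+v)$ and $\rho:=|z-x_a|$. If $\rho=0$, this is \eqref{e:calib}. If $\rho>0$, the set $(z+\K)\cap B(z,\rho)$ fills a fixed proportion of the Euclidean ball $B(x_a,2\rho)$. For small $\rho$ it therefore contains a point $x'\in A$, and Lemma~\ref{cone} with $h=x'-z$ gives \eqref{e:calm}. For $\rho$ bounded away from zero, \eqref{e:calm} holds because the other terms are bounded.

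The rays $a\in\A_0$ for which \eqref{e:calm} holds with a given constant form a compact set. The least nonzero singular value of $B_a$ is a positive Borel function of $a$. So there is a compact set $\A\subset\A_0$ with $\hat\g(\A)>0$ on which $C_a\le C$ and $B_a$ has a right inverse of norm at most $C$ on its image.

Taking $b=a$ in \eqref{e:calm} and differentiating at $v=0$, we get $|\langle\nabla J(w_a),v\rangle|\le C|B_av|$ for all $v$. This yields $p_a$. To prove \eqref{e:semiconcave} we may assume $|x_a-x_b|$ small. Let $h$ be the orthogonal projection of $x_a-x_b$ onto $\im B_b$, and choose $v$ with $B_bv=-h$ and $|v|\le C|h|$. Then
\[
E(q_b,w_b+v)=x_b+h+O(|h|^2),\qquad J(w_b+v)-J(w_b)=-p_bh+O(|h|^2),
\]
and \eqref{e:calm} gives \eqref{e:semiconcave}.
\end{proof}

\section{Density of the interpolations}\label{density}

\subsection{Carnot-Carath\'eodory spaces}\label{densitycc}
Let $\A$ be given by Proposition~\ref{goodrays}, in a small neighborhood of $(q_0,w_0)$. For $t\in(0,T)$, $\rho\in(0,1)$ and $a\in\A$, consider the box
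\[
R_a:=\{B_av+h;\ v=0\text{ on }(t,T],\ |v|\le\rho,\ h\in\R^n,\ |h|\le\rho^2\}
\]
and its transported copy $R_a':=\s_a(t)+P^a_tR_a$. In this subsection constants do not depend on $a$, $b$, $t$ or $\rho$.

\begin{lem}\label{shortening}
There are $t_0,C>0$ such that, if $t\le t_0$, $a,b\in\A$ and $R'_a\cap R'_b\ne\emptyset$, then $x_a\in x_b+CR_b$.
\end{lem}

\begin{proof}
Set $\Delta\s:=\s_a-\s_b$, $\Delta w:=\1_{[0,t]}(w_a-w_b)$ and $\kappa:=\rho+\sqrt t\,|\Delta w|$. We have $|\Delta\s(t)|\le C\rho$ and $\int_0^t|\Delta w(s)|\,ds\le\kappa$. Gronwall's lemma gives
\[
|\Delta\s(s)|+|P^a_s-P^b_s|\le C\kappa\quad\text{for }s\in[0,t].
\]
Hence $|(B_a-B_b)v|\le C\kappa|v|$ if $v$ vanishes on $(t,T]$. Since the two boxes meet, there is such a $v$, with $|v|\le2\rho$, for which
\[
\Delta\s(t)=P^c_tB_cv+O(\kappa^2)\quad\text{for both }c=a\text{ and }c=b.
\]
For both values of $c$ we also have, pointwise on $[0,t]$,
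\[
\tfrac{d}{ds}\Delta\s=DX_{w_c}(\s_c)\Delta\s+X_{\Delta w}(\s_c)+O\big(\kappa^2+\kappa|\Delta w(s)|\big),
\]
so that $\Delta\s(t)=P^c_t(x_a-x_b+B_c\Delta w)+O(\kappa^2)$. Therefore
\begin{equation}\label{e:start}
x_a-x_b=B_c(v-\Delta w)+O(\kappa^2),\qquad c=a,b.
\end{equation}

We add \eqref{e:semiconcave} for $(a,b)$ and for $(b,a)$. By \eqref{e:start} this gives $(p_b-p_a)(x_a-x_b)\le C\kappa^2$. On the other hand, applying $p_c$ to \eqref{e:start} and using \eqref{e:elliptic}, we find
\[
\begin{split}
(p_b-p_a)(x_a-x_b)&=\langle\nabla J(w_a)-\nabla J(w_b),\Delta w-v\rangle+O(\kappa^2)\\
&\ge C^{-1}|\Delta w|^2-C\rho|\Delta w|-C\kappa^2 .
\end{split}
\]
Thus $|\Delta w|^2\le C(\rho|\Delta w|+\rho^2+t|\Delta w|^2)$. For small $t$ this implies $|\Delta w|\le C\rho$ and $\kappa\le C\rho$. The conclusion is then \eqref{e:start} with $c=b$.
\end{proof}

\begin{prop}\label{bccc}
Under the assumptions of Theorem~\ref{mainthm}, $\mu$ has bounded compression.
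\end{prop}

\begin{proof}
Let $t\le t_0$, let $Z$ be a compact subset of the chart and set $\A_Z:=\{a\in\A;\ \s_a(t)\in Z\}$. Choose a maximal family of rays $b_i\in\A_Z$ whose boxes $R'_{b_i}$ are pairwise disjoint. It is finite, because these boxes contain balls of radius $\rho^2/C$ and lie in the Euclidean $C\rho$-neighborhood $Z_{C\rho}$ of $Z$. By Lemma~\ref{shortening} the sets $x_{b_i}+CR_{b_i}$ cover $\{x_a;\ a\in\A_Z\}$. Since $\det P^a_t$ is bounded below,
\[
\Leb(\{x_a;\ a\in\A_Z\})\le C\sum_i\Leb(R'_{b_i})\le C\Leb(Z_{C\rho}).
\]
Letting $\rho\to0$, we obtain
\begin{equation}\label{e:volume}
\Leb(\{x_a;\ a\in\A_Z\})\le C\Leb(Z).
\end{equation}
Choose a nonzero $\g'\le\g$, concentrated on $\{a(x,y)\in\A\}$, with $(\pi_1)_\sharp\g'\le\Leb$. Let $\omega$ be its image under $(x,y)\mapsto(x,\s_{a(x,y)}(t),y)$. Conditions (i) and (ii) of Definition~\ref{bc} are clear. By \eqref{e:volume}, $(\pi_2)_\sharp\omega\le C\Leb$, which gives (iii).
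\end{proof}

\subsection{Spaces with the Measure Contraction Property}
A space as in Theorem~\ref{mcpthm} is proper \cite{ohta}. We use only the following direct consequence of \cite[Definition~2.1]{ohta}. Call $z$ a \emph{$t$-point} of $(x,y)$ if $d(x,z)=t\,d(x,y)$ and $d(z,y)=(1-t)\,d(x,y)$.
\begin{quote}
$(\ast)$ For every compact set $S$ there is $C$ such that, for all $y\in S$ and $t\in(0,\frac12]$, some measure $\eta_{y,t}$ on $X\times X$ has first marginal $\m\lfloor S$, has second marginal at most $C\m$, and is concentrated on pairs $(x,z)$ where $z$ is a $t$-point of $(x,y)$.
\end{quote}

\begin{prop}\label{bcmcp}
In a proper space satisfying $(\ast)$, every probability measure $\mu\ll\m$ has bounded compression.
\end{prop}

\begin{proof}
Given $u$ and $\g$, choose a nonzero $\g'\le\g$ whose marginals $\mu'$, $\nu'$ have disjoint compact supports and such that $\mu'=f\m$ with $f\le1$. Let $S$ be the union of these supports and fix $t\in(0,\frac12]$. Let $\mathcal C$ be the set of measures $\omega$ on the compact set
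\[
\{(x,z,y);\ x,y\in S,\ z\text{ is a $t$-point of }(x,y)\}
\]
such that $(\pi_1)_\sharp\omega=\mu'$ and $(\pi_2)_\sharp\omega\le C\m$, with $C$ given by $(\ast)$. It is convex and weakly compact.

For $y_1,\dots,y_l\in S$ and $\psi_1,\dots,\psi_l\in\R$, consider the disjoint cells
\[
U_i:=\{x\in X;\ d(x,y_i)+\psi_i<d(x,y_j)+\psi_j\text{ for all }j\ne i\}.
\]
They cover $\mu'$-almost all of $X$ provided the differences $\psi_i-\psi_j$ avoid a countable set. By the triangle inequality, if $x\in U_i$ then every $t$-point of $(x,y_i)$ lies in $U_i$. Hence the measures $(f\1_{U_i})(x)\,\eta_{y_i,t}\otimes\delta_{y_i}$ have mutually singular second marginals, and their sum belongs to $\mathcal C$. Given a continuous function $\psi$ on $S$, we take finer and finer nets $\{y_i\}$, with $\psi_i$ close to $\psi(y_i)$, and get
\[
\min_{\omega\in\mathcal C}\int(d(x,y)+\psi(y))\,d\omega\le\int\min_{y\in S}(d(x,y)+\psi(y))\,d\mu'\le\int(d(x,y)+\psi(y))\,d\g'.
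\]
By the minimax theorem a single $\omega\in\mathcal C$ satisfies $\int(d+\psi)\,d\omega\le\int(d+\psi)\,d\g'$ for all $\psi$. This forces $(\pi_3)_\sharp\omega=\nu'$ and
\[
\int d(x,y)\,d\omega\le\int d(x,y)\,d\g'=\int u\,d\mu'-\int u\,d\nu'.
\]
So $(x,y)\in\G_u$ for $\omega$-a.e. $(x,z,y)$. Finally $0<d(x,z)\le t\operatorname{diam}S$, because the two supports are disjoint.
\end{proof}

\section{Solution to Monge's problem}\label{conclusion}

We return to the setting of Section~\ref{opttrans} and assume that $\mu$ has bounded compression. We say that a measure $\g$ on $X\times X$ \emph{decides} a Borel set $B$ if there is a Borel set $F$ such that $\1_F(x)=\1_B(y)$ for $\g$-a.e. $(x,y)$. Deciding $B$ is the same as deciding its complement $B^c$.

\begin{lem}\label{decide}
Let $u\in\Lip_1(d)$, let $B$ be a Borel set and let $\g_0$ be a measure concentrated on $\G_u\cap(B^c\times X)$ with $(\pi_1)_\sharp\g_0\le\mu$. Then some measure concentrated on $\G_u$ has the same marginals as $\g_0$ and decides $B$.
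\end{lem}

\begin{proof}
By \eqref{e:cont}, among the measures on $\G_u$ with these marginals there is one, $\g$, which minimizes
\[
I(\g):=\int\arctan(u(x))\,\1_B(y)\,d\g(x,y).
\]
Let $\alpha$ and $\beta$ be the first marginals of $\g\lfloor(X\times B)$ and $\g\lfloor(X\times B^c)$. We must show that they are mutually singular. If they are not, then, both being absolutely continuous, there is a compact set $A$ with $\alpha(A)>0$ and $\m\lfloor A\ll\beta$.

The measure $\g\lfloor(A\times B)$ does not charge the diagonal, since $x\notin B$ for $\g$-a.e. $(x,y)$. Definition~\ref{bc} applied to it provides $\g'$, $C$ and $\omega$. The measure $(\pi_2)_\sharp\omega\le C\m$ has the same mass as $\g'$ and is concentrated on the closed $t$-neighborhood $A_t$ of $A$. Since $\m(A_t\setminus A)\to0$, we can choose $t$ so that it charges $A$. Then the measure $\zeta:=\min((\pi_2)_\sharp\omega,\beta)$ is nonzero.

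Disintegrate $\omega$ with respect to $z$ and $\g\lfloor(X\times B^c)$ with respect to its first variable, and integrate the product of the conditional measures against $\zeta$. We obtain a nonzero measure $\tau$ on quadruples $(x,z,y,y')$ such that
\[
(x,z,y)_\sharp\tau\le\omega,\qquad(z,y')_\sharp\tau\le\g\lfloor(X\times B^c).
\]
We first replace $\g'$ by $(x,y)_\sharp\omega$, and then exchange the targets $y$ and $y'$:
\[
\tilde\g:=\g-\g'+(x,y)_\sharp\omega-(x,y)_\sharp\tau-(z,y')_\sharp\tau+(z,y)_\sharp\tau+(x,y')_\sharp\tau.
\]
This measure is nonnegative and has the same marginals as $\g$. It is concentrated on $\G_u$ by transitivity. The measures $\g'$ and $(x,y)_\sharp\omega$ live on $X\times B$ and have the same first marginal, so they give the same value to $I$. Since $y\in B$, $y'\notin B$ and $u(z)<u(x)$ hold $\tau$-a.e., we get
\[
I(\tilde\g)-I(\g)=\int\big(\arctan u(z)-\arctan u(x)\big)\,d\tau<0,
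\]
a contradiction.
\end{proof}

\begin{thm}\label{mainthmbis}
Assume that $\mu$ has bounded compression and that $W_1(\mu,\nu)<+\infty$. Then the optimal plans induced by maps form a dense $G_\delta$ subset of $\Pi_1(\mu,\nu)$.
\end{thm}

\begin{proof}
Let $u$ be given by Theorem~\ref{duality}. For a plan $\g$ with conditional measures $\g_x$ and a Borel set $B$, set
\[
D_B(\g):=\inf_{F\text{ Borel}}\int|\1_F(x)-\1_B(y)|\,d\g=\int\min(\g_x(B),\g_x(B^c))\,d\mu(x).
\]
By \eqref{e:cont}, $D_B$ is upper semicontinuous. So $\{D_B=0\}$, which is the set of optimal plans deciding $B$, is a $G_\delta$ subset of $\Pi_1(\mu,\nu)$.

This set is dense. Indeed, let $\g\in\Pi_1(\mu,\nu)$ and partition $X$ into countably many Borel sets $A_i$ of diameter at most $\e$, each contained in $B^c$ or in $B$. Apply Lemma~\ref{decide} to each $\g\lfloor(A_i\times X)$, with $B$ or with $B^c$ accordingly, and add up the results. We get a plan $\g_\e\in\Pi_1(\mu,\nu)$ which decides $B$. On each $A_i\times X$ it has the same second marginal as $\g$. Hence $|\int\varphi\,d(\g_\e-\g)|\le2\e\Lip(\varphi)$ for all bounded Lipschitz functions $\varphi$, and $\g_\e\to\g$.

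Let $(B_j)$ be a countable basis of open sets. By Baire's theorem $\bigcap_j\{D_{B_j}=0\}$ is a dense $G_\delta$. A plan belongs to it if and only if $\g_x$ is a Dirac mass for $\mu$-a.e. $x$, i.e., if and only if it is induced by a map.
\end{proof}

A map which induces an optimal plan solves Monge's problem. Theorems~\ref{mainthm} and~\ref{mcpthm} thus follow from Theorem~\ref{mainthmbis} and Propositions~\ref{bccc} and~\ref{bcmcp}.

\section{A counterexample in $\hn$}\label{example}

We prove Theorem~\ref{counter}. It is known that a set of full measure can meet each curve of a disjoint family at most once, and that this obstructs the construction of transport maps ray by ray \cite{akp}. We realize such a family as the transport rays of a smooth potential. The curves come from Katok's foliation, described in \cite{milnor}. The norm is built from their tangent field, in the spirit of Ma\~n\'e's Lagrangians.

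\subsection{The norm}
For $v\in\Cn\setminus\{0\}$ write $v_j=R\,\alpha_je^{i\varphi_j}$, where $R:=\sum_j|v_j|$, $\alpha_j\ge0$ and $\sum_j\alpha_j=1$. Set $N_2(v):=\sqrt{n-1/2}\,|v|$. The ratio $N_2/R$ is larger than $1$ if some $\alpha_j$ vanishes, and smaller than $1$ if all $\alpha_j=1/n$. So we can fix $\e>0$ such that
\begin{equation}\label{e:eps}
\begin{aligned}
N_2&\ge(1+\e)^2R&&\text{if }\min\nolimits_j\alpha_j\le2\e,\\
R&\ge(1+\e)N_2&&\text{if }\max\nolimits_j|\alpha_j-1/n|\le\e.
\end{aligned}
\end{equation}

\begin{lem}\label{norm}
Let $a:\R^n\to\R^n$ be continuous and $\pi$-periodic in each variable, with $\sum_ja_j=1$ and $|a_j-1/n|\le\e$. There is a strictly convex norm on the real vector space $\Cn$, of class $C^\infty$ away from $0$, such that $\|v\|\ge R$, with equality for $v\neq0$ if and only if $\alpha=a(\varphi)$.
\end{lem}

\begin{proof}
We work on the cone $U:=\{\min_j\alpha_j\ge\e\}$, where
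\[
\Hess R=R\sum_j\alpha_j\,d\varphi_j^2\ge\e R\,|d\varphi|^2 .
\]
Choose smooth $\pi$-periodic maps $a^l$ with $|a^l-a|\le1/l$, and set $\theta_l:=|\alpha-a^l(\varphi)|^2-l^{-2}$. The function $R\theta_l$ is $1$-homogeneous, so its Hessian is a quadratic form in $(d\alpha,d\varphi)$. It equals $2R|d\alpha|^2$ when $d\varphi=0$. Hence $\Hess(R\theta_l)\ge R|d\alpha|^2-C_l\Hess R$ on $U$. Let $g$ be smooth and convex on $\R$, with $g=0$ on $(-\infty,0]$ and $g'>0$ on $(0,+\infty)$. With $g,g',g''$ evaluated at $\theta_l$,
\[
\begin{split}
\Hess(R\,g(\theta_l))&=Rg''\,d\theta_l^2+g'\Hess(R\theta_l)+(g-\theta_lg')\Hess R\\
&\ge g'R\,|d\alpha|^2-C_l'\Hess R.
\end{split}
\]
If the numbers $c_l>0$ are small enough, the function $N_1:=R+\sum_lc_lR\,g(\theta_l)$ is therefore smooth on $U$, satisfies $R\le N_1\le(1+\e)R$, and
\begin{equation}\label{e:hessN}
\Hess N_1\ge\tfrac12\Hess R+R\sum_lc_l\,g'(\theta_l)\,|d\alpha|^2 .
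\end{equation}
All the $\theta_l$ are nonpositive if and only if $\alpha=a(\varphi)$. So $N_1=R$ exactly on this set. Moreover, if $N_1$ is affine on a segment in $U$, then \eqref{e:hessN} shows that $\varphi$ is constant on it and that $d\alpha=0$ along it wherever $\alpha\ne a(\varphi)$. Thus $\alpha$ is constant too, and the segment is radial.

Let $\chi$ be a smooth convex function with $\chi(x)\ge\max(x,1)$, and with equality outside $((1+\e)^{-1},1+\e)$. The function $H(x_1,x_2):=x_2\chi(x_1/x_2)$ is convex, $1$-homogeneous and nondecreasing in each variable on $(0,+\infty)^2$. Set $\|v\|:=H(N_1,N_2)$ on $U$ and $\|v\|:=N_2$ elsewhere. By \eqref{e:eps} the two expressions agree near the boundary of $U$. So $\|\cdot\|$ is even, $1$-homogeneous and smooth away from $0$. On $U$ its Hessian is at least $\partial_1H\Hess N_1+\partial_2H\Hess N_2$, so it is a norm.

Suppose that it is affine on a nonradial segment. Since $\Hess N_2$ is positive along this segment, the segment lies in $U$ and $\partial_2H=0$ on it. Then $\partial_1H>0$ and $N_1$ is affine on it, which we have excluded. So the norm is strictly convex. The comparison with $R$ follows from \eqref{e:eps} and the corresponding property of $N_1$.
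\end{proof}

\subsection{The flow}
Fix $\tau:=\pi/100$, and set $s(\varphi):=\sum_j\varphi_j$ for $\varphi\in\R^n$.

\begin{lem}\label{katok}
There is a map $a$ as in Lemma~\ref{norm} such that:
\begin{enumerate}
\item the equation $\dot\varphi=a(\varphi)$ has unique solutions, and its flow at time $\tau$ is a translation;
\item there is a Borel function $S$ on $\R^n$, constant along solutions, such that $S=s$ a.e. on $\{|s|<\tau/4\}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $p\in[\frac13,\frac23]$, let $m_p$ be the law of a number in $[0,1]$ whose binary digits are independent and equal to $0$ with probability $p$. Let $F_p$ be its distribution function, extended to a homeomorphism of $\R$ by $F_p(\beta+1)=F_p(\beta)+1$. A dyadic interval $Q$ of generation $l$ satisfies $m_p(Q)\le(2/3)^l$ and $|\partial_pm_p(Q)|\le3l\,m_p(Q)$. Up to a countable set, any interval $I\subset[0,1]$ is a disjoint union of dyadic intervals, at most two of each generation. So $m_p(I)$ is $C^1$ in $p$. Splitting the sum at a generation of order $\log(1/m_p(I))$, we get
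\begin{equation}\label{e:loglip}
|\partial_pm_p(I)|\le C\,m_p(I)\,\big(1+\log(1/m_p(I))\big).
\end{equation}
In particular $\partial_pF_p(\beta)$ is jointly continuous, and it is $1$-periodic in $\beta$.

Set $p(s):=\frac12+\frac16\sin(2\pi s/\tau)$, and let $\ell>0$ be such that $\pi/\ell$ is an integer. The graphs $r=\ell F_{p(s)}(\beta)$, $\beta\in\R$, partition the $(s,r)$-plane. Their slope $b(s,r)$ is continuous, $\tau$-periodic in $s$, $\ell$-periodic in $r$, and bounded by $C\ell$. By \eqref{e:loglip} it is log-Lipschitz in $r$. By Osgood's criterion these graphs are the only solutions of $dr/ds=b(s,r)$. Put $r:=\varphi_1-\varphi_2$ and
\[
a(\varphi):=\tfrac1n(1,\dots,1)+\tfrac12\,b(s,r)\,(1,-1,0,\dots,0).
\]
For small $\ell$ this map is as in Lemma~\ref{norm}. The equation $\dot\varphi=a(\varphi)$ reads $\dot s=1$, $\dot r=b(s,r)$ and $\dot\varphi_j=1/n$ for $j\ge3$. Since $p$ is $\tau$-periodic, (i) follows.

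The label $\beta$ is a continuous function of $\varphi$, constant along solutions. For fixed $s$, the uniform law of $r$ on a period corresponds to the law $m_{p(s)}$ of $\beta$ modulo $1$. By the law of large numbers and Fubini's theorem, for a.e. $\varphi$ the frequency of zeros in the binary expansion of $\beta$ modulo $1$ equals $p(s)$. Define $S(\varphi)$ as the point of $(-\tau/4,\tau/4)$ where $p$ equals this frequency, and as $0$ if there is none. Since $p$ is injective on that interval, (ii) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{counter}}
We use coordinates $(\xi,\eta,t)$ on $\hn$ in which the horizontal left invariant vector fields are $X_j=\partial_{\xi_j}+2\eta_j\partial_t$ and $Y_j=\partial_{\eta_j}-2\xi_j\partial_t$. We identify $v\in\Cn$ with $\sum_j(\operatorname{Re}v_j)X_j+(\im v_j)Y_j$. Let $d$ be the distance defined by the norm of Lemma~\ref{norm}, with $a$ given by Lemma~\ref{katok}.

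On the slab $\Sigma:=\{\max_j|\xi_j|<1\}$ set $\varphi_j:=\arcsin\xi_j$ and
\[
f:=-\frac t4+\sum_{j=1}^n\Big(\frac{\xi_j\eta_j}2+\int_0^{\xi_j}\sqrt{1-\varrho^2}\,d\varrho\Big).
\]
Then $X_jf=\cos\varphi_j$ and $Y_jf=\sin\varphi_j$. Along a horizontal curve in $\Sigma$ with control $v$, $\|v\|=1$, we therefore have
\[
\dot f=\sum_j\operatorname{Re}(v_je^{-i\varphi_j})\le\sum_j|v_j|\le1,
\]
and $\dot f=1$ if and only if $v_j=a_j(\varphi)e^{i\varphi_j}$ for all $j$. In that case $\dot\varphi=a(\varphi)$, while the functions $\eta_j+\cos\varphi_j$ and $f-s(\varphi)$ are constant. Together with $\varphi$, these $n+1$ functions form a smooth system of coordinates on $\Sigma$. So the curves with $\dot f=1$ are the orbits of a continuous local flow $\Phi_\theta$. By Lemma~\ref{katok}(i), $\Phi_\tau$ and $\Phi_{2\tau}$ are smooth diffeomorphisms near the origin.

Since $\|v\|\ge|v|$, minimal curves between points of the $d$-ball $B(0,3\tau)$ stay in $\Sigma$. For $x,y$ in this ball we thus have $f(y)-f(x)\le d(x,y)$, with equality if and only if $y=\Phi_\theta(x)$ for some $\theta\ge0$.

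Let $\mu$ be a probability measure with a smooth density supported in $B(0,\tau)\cap\{|s|<\tau/4\}$, where $s$ and $S$ are viewed as functions on $\Sigma$. Set
\[
\g:=\tfrac12(\mathrm{Id},\Phi_\tau)_\sharp\mu+\tfrac12(\mathrm{Id},\Phi_{2\tau})_\sharp\mu,\qquad\nu:=(\pi_2)_\sharp\g.
\]
The measure $\nu$ has a smooth density supported in $B(0,3\tau)$. The plan $\g$ has cost $\int f\,d\nu-\int f\,d\mu$. So it is optimal, and every optimal plan is concentrated on pairs $(x,\Phi_\theta(x))$. For almost all such pairs $(x,y)$, Lemma~\ref{katok}(ii) gives $s(x)=S(x)=S(y)$, hence
\[
x=\Phi_{S(y)-s(y)}(y).
\]
An optimal plan is therefore determined by its second marginal, and $\g$ is the only one. It is not induced by a map. Since $\mu$ has no atoms and the cost is continuous, the infimum in Monge's problem equals $W_1(\mu,\nu)$ \cite{pratelli}. Hence it is not attained.\qed

\section{Extension to other Carnot-Carath\'eodory spaces}\label{extensions}

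Nondegeneracy was used only to obtain bounded compression. That estimate is immediate for minimal curves which begin by following a fixed smooth vector field. So Theorem~\ref{mainthm} still holds if all degenerate minimal curves are integral curves of countably many smooth vector fields.

This covers the model filiform groups of every step, whose only nonzero brackets are $[X_1,X_j]=X_{j+1}$, $2\le j<n$. Indeed, along an abnormal lift the functions $h_j:=\lambda X_j$ satisfy $h_1=h_2=0$ and $\dot h_j=w_1h_{j+1}$ for $2\le j<n$. By induction they all vanish a.e. on $\{w_1\ne0\}$, so this set is negligible. Abnormal minimal curves thus follow $\pm X_2$ at unit speed.

We do not know whether Monge's problem is solvable on every complete sub-Riemannian manifold. In the free Carnot group of rank three and step three, for instance, all horizontal lines are degenerate and Lemma~\ref{pointed} does not apply to them. By Theorem~\ref{mainthmbis}, it would suffice to prove bounded compression, and branching plays no role. Theorem~\ref{counter} shows that any proof must use more than the smoothness and strict convexity of the norm. We have also left aside non-elliptic norms on $\mathbb H^1$, where the construction of Section~\ref{example} is not available.

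\end{document}
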